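\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Zero}{\mathsf{Zero}}
\newcommand{\Pos}{\mathsf{Pos}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{Furthest Pair in Low Dimension Is Equivalent to Orthogonal Vectors}
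\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Furthest Pair, Bichromatic Closest Pair, Maximum Inner Product and Hopcroft's problem can be solved in $n^{2-\Theta(1/d)}$ time in each fixed dimension $d$. Saha, Xu and Ye [arXiv 2026] showed that under the Orthogonal Vectors Hypothesis (OVH) they need $n^{2-o(1)}$ time in every constructible dimension $d=\omega(1)$, with $O(\log n)$ bits per coordinate. We strengthen this theorem in two ways.

First, we turn it into an equivalence. Unconditionally, as $d\to\infty$, the optimal exponent of each of the four problems on $O(\log n)$-bit coordinates converges to the optimal exponent of Boolean Orthogonal Vectors in dimension $O(\log n)$. Thus the problems need quadratic time in all superconstant dimensions if and only if OVH holds. Our reduction to Orthogonal Vectors applies to every fixed semialgebraic relation between two points.

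Second, we show that the lower bound needs only $O(\log n)$ bits per \emph{point}, that is, coordinates of size $n^{O(1/d)}$. This is optimal. It follows that, under OVH, a $(1+\eta)$-approximate furthest pair cannot be found in $f(d)\,n^{2-\delta}\eta^{-o(d)}$ time.
\end{abstract}

\section{Introduction}

Many geometric questions ask for one special pair among $n$ points. We study four of them, for points in $\Z^d$.
\begin{itemize}
\item \textit{Furthest Pair.} Find two points of a given list at maximum Euclidean distance.
\item \textit{Bichromatic Closest Pair.} Given lists $\calA,\calB$, minimize $\|x-y\|_2$ over $x\in\calA$, $y\in\calB$.
\item \textit{Maximum Inner Product} ($\Z$-Max-IP). On the same input, maximize $x\cdot y$.
\item \textit{Hopcroft's problem} ($\Z$-OV). On the same input, find a pair with $x\cdot y=0$ if there is one.
\end{itemize}
The classical algorithms for all four take $n^{2-\Theta(1/d)}$ time for fixed $d$ \cite{Yao82,AESW90,Mat92,Cha93}, so their advantage over brute force fades as $d$ grows. The standard explanation is a reduction from Orthogonal Vectors (OV), which asks whether two lists of $n$ Boolean vectors contain an orthogonal pair.

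\begin{definition}[OVH]
The Orthogonal Vectors Hypothesis says that no single $\delta>0$ allows OV in dimension $c\log n$ to be solved in $O(n^{2-\delta})$ time for all constants $c$.
\end{definition}

Under OVH, Williams \cite{Wil18} proved an $n^{2-o(1)}$ lower bound for the four problems in dimension $\poly(\log\log n)$. Chen \cite{Che20} lowered the dimension to $2^{O(\log^*n)}$. Saha, Xu and Ye \cite[Theorem 4.7]{SXY26} then reached every constructible $d=\omega(1)$, using the number fields behind the counterexample to the unit distance conjecture \cite{Ope26}. Their theorem is stated for $O(\log n)$-bit coordinates. For slowly growing $d$, their proof gives $O(\log n\cdot\log d/\sqrt d)$ bits for $\Z$-OV and $O(\log n\cdot\log d/d^{1/4})$ bits for the other three problems.

The dimension in that theorem cannot be lowered to a fixed constant. What remains to be settled is the size of the coordinates and the hypothesis. The hypothesis has recently become a pressing issue. The main evidence for OVH was that it follows from the Strong Exponential Time Hypothesis (SETH) \cite{Wil05}, and in October 2026 OpenAI and Anthropic announced refutations of SETH (see the accounts in \cite{Chu26,Fis26}). OVH itself remains open \cite{Chu26}. One may hope that exact geometric problems, which involve multiplying long integers, are hard for a more robust reason.
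\begin{center}
\textit{Could the four problems need quadratic time in all superconstant dimensions\\ even if OVH is false?}
\end{center}
For $O(\log n)$-bit coordinates we show that the answer is no. We also determine how small the coordinates of hard instances can be.

\begin{theorem}[Informal Theorem~\ref{thm:main} and Corollary~\ref{cor:iff}]\label{thm:intro}
Let $\Pi$ be any of the four problems.
\begin{enumerate}
\item If OVH holds, then for every $\delta>0$ there is a constant $C$ such that $\Pi$ has no $O(n^{2-\delta})$-time algorithm in any constructible dimension $C\le d\le\log n$, even on coordinates of absolute value at most $n^{C/d}$.
\item If OVH fails, then there is one $\delta>0$ such that $\Pi$ on $O(\log n)$-bit coordinates can be solved in $O(n^{2-\delta})$ time in every constant dimension, and also in some dimension $d=\omega(1)$.
\end{enumerate}
In either case, the optimal exponent of $\Pi$ in dimension $d$ tends, as $d\to\infty$, to the optimal exponent of OV in dimension $O(\log n)$.
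\end{theorem}

The coordinate bound in the first part is optimal up to the value of $C$. Indeed, if $d=o(\log n)$ and the coordinates are at most $n^{1/(3d)}$, then there are only $n^{1/3+o(1)}$ distinct points, and sorting followed by brute force takes near-linear time. The bound also shows that the exponent $O(d)$ in the simple grid algorithm, which finds a $(1+\eta)$-approximate furthest pair in $O(n+\eta^{-O(d)})$ time, is necessary under OVH (Corollary~\ref{cor:approx}).

The second part is our main contribution. The closest earlier work is by Chen and Williams \cite{CW19}. They proved that OV is subquadratically equivalent to \emph{Boolean} inner product problems in dimension $O(\log n)$, and to $(1+\Omega(1))$-\emph{approximate} Furthest Pair and Bichromatic Closest Pair. The exact problems correspond to relative error $1/\poly(n)$, which their reductions do not reach. Testing $x\cdot y$ modulo all small primes reduces Hopcroft's problem to OV in dimension $(\log n)^{O(d)}$, an observation that we believe is also due to them. That dimension is too large for a failure of OVH to help. We know of no earlier reduction from any of the four exact problems, in arbitrary fixed dimension, to OV in dimension $O(\log n)$.

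Our reduction works for every fixed semialgebraic predicate (Theorem~\ref{thm:semi}), and this gives OVH support that does not come from SETH. For example, if OVH fails, then affine degeneracy testing in $\Z^d$ takes $O(n^{(1-\gamma)d})$ time for a fixed $\gamma>0$ and all large $d$ (Corollary~\ref{cor:more}). The classical bound is $O(n^d)$ \cite{EOS86}.

\subsection{Technical Overview}

Both directions use one object: a lattice $\Lambda\subseteq\R^N$ that is closed under coordinatewise multiplication and is evenly spread in axis-parallel boxes of every shape. Each box of volume less than $1$ contains at most one lattice point. Each box of volume $R^N$ contains at least one, where $R$ is an absolute constant. We can therefore specify a lattice point either by giving all $N$ coordinates to constant precision, or by giving one coordinate to $\Theta(N)$ bits and bounding the others. Both descriptions respect sums and products.

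The lattice is the ring of integers of a totally real field in a class field tower. Such towers were introduced into this problem in \cite{SXY26}, following \cite{Ope26}, and were used earlier to construct codes \cite{Len86,Gur03}. We need only real embeddings, so the split primes and class number estimates of \cite{SXY26} do not appear.

\paragraph{From bits to integers.}
As in \cite{Wil18,Che20,SXY26}, cut a Boolean vector into $L$ blocks of $b$ bits. We move a scaled copy of each block to a nearby lattice point and record that point's first coordinate to high precision. This gives one integer of $O(b\log L)$ bits per block, compared with $O(b\sqrt L\log L)$ bits in \cite[Lemma 3.1]{SXY26}. To get optimal coordinates, we keep $L$ constant as the dimension grows and run many copies of this gadget side by side. We guess the value of each copy and check all guesses with one sum of squares, a device from \cite{ALW14}. This last step would also work with the gadget of \cite{SXY26}.

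\paragraph{From integers to bits.}
Now let $x,y\in\Z^d$ have $m$-bit entries. We want to write ``$x\cdot y=0$'' as an OR of $2^{\eps m}$ Boolean orthogonality tests of dimension $O(m)$. Take $N=\Theta(m/r)$ for a large constant $r$, and scale the entries into $[-1,1]$. A first attempt lifts each entry to a lattice point whose first coordinate matches it up to an error of about $2^{-rN}$. The other coordinates then have size $O(2^r)$. The inner product of the lifted vectors is a lattice point $z$, whose first coordinate is tiny exactly when $x\cdot y=0$. For a fixed $\zeta\in\Lambda$, the equation $z=\zeta$ can be checked in each coordinate with constant precision, and this is one orthogonality test of dimension $O(N)$. The difficulty is the number of candidates $\zeta$. The other coordinates of $z$ have size about $4^r$, so there are about $2^{-rN}4^{rN}=2^{\Theta(m)}$ candidates.

We fix this by making the product unbalanced. We expand each entry of $x$ in base about $2^N$, using as digits $r$ lattice points whose coordinates are all $O(1)$. The powers of the base are moved to the side of $y$ \emph{before} lifting. The other coordinates of $z$ now have size $O(dr2^r)$. The factors $2^{-rN}$ and $2^{rN}$ cancel, and only $O(dr)^N\le 2^{\eps m}$ candidates remain. Pairing the digits of one number with precomputed multiples of another is familiar from homomorphic encryption \cite{BV11}.

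\paragraph{Inequalities and uniformity.}
We use the same unbalancing twice more, over $\Z$. It turns the inequality $x\cdot y>0$ into few equations, and it turns one equation on $m$-bit integers into a system of equations on $O(\log m)$-bit integers. After two rounds of the latter step, the lattice gadget is small enough to be found by exhaustive search. This way of obtaining uniformity is due to Chen \cite{Che20}, who used it in the other direction.

\paragraph{Statement on AI use.}
This paper was produced by an AI system. Its proofs have not been machine-checked.

\section{Preliminaries}

Logarithms are in base $2$, and $[k]=\{1,\dots,k\}$. Bounds on coordinates refer to absolute values. Input lists may contain repetitions, and an algorithm for one of the four problems outputs a pair (or ``none'', for $\Z$-OV). A function $d(n)$ is \emph{constructible} if it is computable in $n^{o(1)}$ time.

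We use the word RAM with $\Theta(\log n)$-bit words. Our reductions are deterministic unless stated otherwise. The results therefore hold when ``algorithm'' means deterministic throughout, and also when it means bounded-error randomized throughout. In the latter case each oracle call is repeated $O(\log n)$ times.

\begin{definition}[Exponents]
The \emph{exponent} of a problem is the infimum of all $a\ge1$ for which it has an $O(n^a)$-time algorithm. Let $\tau_c$ be the exponent of OV in dimension $\ceil{c\log n}$, and let $\tau:=\sup_{c\ge1}\tau_c$.
\end{definition}

Thus $1\le\tau\le2$, and OVH is the statement $\tau=2$. Our reductions to OV have the following form, which is a restatement of the $\Sigma_2$ communication protocols used in \cite{CW19}.

\begin{definition}[Cover]
Let $P$ be a predicate on a finite set $X\times Y$. A \emph{cover} of $P$ of size $s$ and width $w$ consists of maps $f_t:X\to\{0,1\}^w$ and $g_t:Y\to\{0,1\}^w$, for $t\in[s]$, such that
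\[
P(x,y)\quad\Longleftrightarrow\quad f_t(x)\cdot g_t(y)=0\ \text{ for some }t\in[s].
\]
\end{definition}

\begin{fact}\label{fact:closure}
If predicates $P_i$ have covers of size $s_i$ and width $w_i$, then $\bigwedge_iP_i$ has a cover of size $\prod_is_i$ and width $\sum_iw_i$, and $\bigvee_iP_i$ has a cover of size $\sum_is_i$ and width $\max_iw_i$. Every predicate on $X\times Y$ has a \emph{trivial cover} of size $1$ and width $|X|$.
\end{fact}

\begin{proof}
For the conjunction, choose one index from each cover and concatenate the vectors. For the disjunction, pad with zeros and take all the maps. For the trivial cover, send $x$ to the indicator vector of $\{x\}$, and send $y$ to the indicator vector of $\{x':\neg P(x',y)\}$.
\end{proof}

For $x,y\in\Z^d$ with entries at most $2^m$, we write $\Zero_{d,m}$ for the predicate $x\cdot y=0$ and $\Pos_{d,m}$ for the predicate $x\cdot y>0$. We also use the Chinese Remainder Theorem (CRT) and a weak consequence of the Prime Number Theorem.

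\begin{fact}\label{fact:primes}
For all sufficiently large $X$, the interval $(X,X^2]$ contains at least $X$ primes.
\end{fact}

\section{Local Reductions in Both Directions}

This section proves that the two gadgets exist. Section~\ref{sec:uniform} shows how to compute them.

\begin{definition}[Encoder]
A \emph{$(b,L)$-encoder of height $H$} is a map $\alpha:\{0,1\}^b\to\Z\cap[-H,H]$ together with a decoder $\psi:\Z\to\Z$ such that, for all $x_1,\dots,x_L,y_1,\dots,y_L\in\{0,1\}^b$,
\[
\psi\Bigl(\sum_{i=1}^L\alpha(x_i)\alpha(y_i)\Bigr)=\sum_{i=1}^Lx_i\cdot y_i .
\]
\end{definition}

\begin{lemma}[Bits to Integers]\label{lem:pack}
There is an absolute integer $\kappa_0\ge1$ such that a $(b,L)$-encoder of height $L^{\kappa_0b}$ exists for all $b\ge1$ and $L\ge2$.
\end{lemma}

\begin{lemma}[Integers to Bits]\label{lem:unpack}
For every $d\ge1$ and $\eps>0$ there is a constant $C$ such that, for all sufficiently large $m$, the predicate $\Zero_{d,m}$ has a cover of size at most $2^{\eps m}$ and width at most $Cm$.
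\end{lemma}

\subsection{Number Theory Preliminaries}

We write $z[j]$ for the $j$-th coordinate of $z\in\R^N$, and $u\circ v$ for the coordinatewise product. A \emph{box} is a product of $N$ closed bounded intervals. All the number theory we need is contained in the next statement, which is proved in Appendix~\ref{app:nt}.

\begin{proposition}[Multiplicative Lattices]\label{prop:lattice}
There is an absolute integer $R\ge2$ such that, for every power of two $N\ge2$, some lattice $\Lambda\subseteq\R^N$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $u,v\in\Lambda$, then $u\circ v\in\Lambda$.
\item Every nonzero $z\in\Lambda$ satisfies $\prod_j|z[j]|\ge1$.
\item A box of volume at most $W^N$ contains at most $(W+1)^N$ points of $\Lambda$.
\item A box of volume at least $R^N$ contains a point of $\Lambda$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Lemma~\ref{lem:pack}}

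Choose a power of two $N$ with $\max\{2,b\}\le N\le2b$, and pad all blocks with zeros to length $N$. Let $\Lambda$ be given by Proposition~\ref{prop:lattice}, and put $S:=8LR$. By (iv), for each block $a$ we can fix $u(a)\in\Lambda$ with $\|u(a)-Sa\|_\infty\le R/2$. In particular $\|u(a)\|_\infty\le2S$.

For $x=(x_1,\dots,x_L)$ and $y=(y_1,\dots,y_L)$, property (i) shows that
\[
z(x,y):=\sum_{i=1}^Lu(x_i)\circ u(y_i)
\]
lies in $\Lambda$. For every $j$,
\[
\Bigl|z(x,y)[j]-S^2\sum_{i=1}^Lx_i[j]\,y_i[j]\Bigr|\le L(SR+R^2/4)\le S^2/4 .
\]
Hence $z(x,y)$ determines $x\cdot y$: round the coordinates of $z(x,y)/S^2$ and add them up.

Every coordinate of $z(x,y)$ is at most $4LS^2$. By (ii), two distinct points $z,z'$ of this form satisfy
\begin{equation}\label{eq:sep}
|z[1]-z'[1]|\ge\Delta:=(8LS^2)^{-(N-1)} .
\end{equation}
This is the product-formula separation used in \cite{SXY26}. Put $M:=7LS/\Delta$, and let $\alpha(a)$ be an integer nearest to $M\,u(a)[1]$. Then
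\[
\Bigl|\sum_{i=1}^L\alpha(x_i)\alpha(y_i)-M^2z(x,y)[1]\Bigr|\le L(2SM+1/4)\le3LSM .
\]
Suppose two pairs $(x,y)$ and $(x',y')$ give the same sum $\sum_i\alpha(x_i)\alpha(y_i)$. Their lattice points then differ in the first coordinate by at most $6LS/M<\Delta$. By \eqref{eq:sep} the points are equal, so $x\cdot y=x'\cdot y'$. A decoder therefore exists. Finally,
\[
|\alpha(a)|\le2SM+1\le(15LS^2)^N\le(960R^2L^3)^{2b}\le L^{\kappa_0b}
\]
for an absolute $\kappa_0$, since $L\ge2$. \qed

\subsection{Proof of Lemma~\ref{lem:unpack}}

Fix an integer $r\ge1$, depending only on $d$ and $\eps$, such that
\begin{equation}\label{eq:r}
\frac{6\log(7drR^4)}{r}\le\eps .
\end{equation}
Let $m\ge r$, and choose a power of two $N$ with $3m/r\le N<6m/r$. Let $\Lambda$ be given by Proposition~\ref{prop:lattice}, and put
\[
B:=2^{N-1},\qquad\theta:=3dr\,B^{-r}.
\]
Since $\theta\le3dr\,2^r8^{-m}$, we have $2\theta<4^{-m}$ for all sufficiently large $m$.

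\paragraph{Lifting real numbers.}
For each $t\in\R$ and each integer $k\ge1$, fix a point $\lambda_k(t)\in\Lambda$ with
\begin{equation}\label{eq:lift}
|\lambda_k(t)[1]-t|\le B^{-k},\qquad|\lambda_k(t)[j]|\le2^kR^2\quad(2\le j\le N).
\end{equation}
It exists by (iv), because these conditions define a box of volume
\[
2B^{-k}\,(2^{k+1}R^2)^{N-1}=2^NR^{2N-2}\ge R^N .
\]

\paragraph{Encoding $x$ and $y$.}
Put $\bar x:=2^{-m}x$ and $\bar y:=2^{-m}y$, so that $\bar x,\bar y\in[-1,1]^d$. For each $i\in[d]$ we expand $\bar x_i$ into digits from $\Lambda$. Start with $t_{i,0}:=\bar x_i$, and for $0\le h<r$ set
\[
u_{i,h}:=\lambda_1(t_{i,h}),\qquad t_{i,h+1}:=B\bigl(t_{i,h}-u_{i,h}[1]\bigr).
\]
By \eqref{eq:lift}, every $t_{i,h}$ lies in $[-1,1]$. Hence $|u_{i,h}[1]|\le2$, and telescoping gives
\begin{equation}\label{eq:digits}
\Bigl|\bar x_i-\sum_{h=0}^{r-1}B^{-h}u_{i,h}[1]\Bigr|=B^{-r}|t_{i,r}|\le B^{-r}.
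\end{equation}
On the other side, set $v_{i,h}:=\lambda_r(B^{-h}\bar y_i)$. The points $u_{i,h}$ depend only on $x$, and the points $v_{i,h}$ depend only on $y$. By (i),
\[
z=z(x,y):=\sum_{i=1}^d\sum_{h=0}^{r-1}u_{i,h}\circ v_{i,h}\in\Lambda .
\]
Replacing each $v_{i,h}[1]$ by $B^{-h}\bar y_i$ changes $z[1]$ by at most $2drB^{-r}$. By \eqref{eq:digits}, the resulting number is within $dB^{-r}$ of $\bar x\cdot\bar y$. Together with \eqref{eq:lift}, this gives
\begin{equation}\label{eq:z}
|z[1]-\bar x\cdot\bar y|\le\theta,\qquad|z[j]|\le2^{r+1}drR^4\quad(2\le j\le N).
\end{equation}

\paragraph{There are few accepting values.}
Let
\[
V:=\bigl\{\zeta\in\Lambda:\ |\zeta[1]|\le\theta\ \text{ and }\ |\zeta[j]|\le2^{r+1}drR^4\text{ for }2\le j\le N\bigr\}.
\]
If $x\cdot y=0$, then $z\in V$ by \eqref{eq:z}. Otherwise $|\bar x\cdot\bar y|\ge4^{-m}>2\theta$, so $|z[1]|>\theta$. Therefore
\begin{equation}\label{eq:V}
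x\cdot y=0\quad\Longleftrightarrow\quad z(x,y)\in V .
\end{equation}
Since $B^r=2^{r(N-1)}$, the box defining $V$ has volume
\[
6drB^{-r}\cdot(2^{r+2}drR^4)^{N-1}=6dr\,(4drR^4)^{N-1}\le(6drR^4)^N .
\]
By (iii), \eqref{eq:r} and $N<6m/r$, we get $|V|\le(7drR^4)^N\le2^{\eps m}$.

\paragraph{Testing one value.}
All coordinates of all $u_{i,h}$ and $v_{i,h}$, including the first, are at most $G:=2^rR^2$. Put $Q:=8drG$, and round each of these coordinates toward zero to a multiple of $1/Q$. For $j\in[N]$, let $a_j(x)$ be the vector of the $dr$ rounded numbers $u_{i,h}[j]$. Define $a'_j(y)$ in the same way from the $v_{i,h}[j]$. Both vectors lie in the alphabet
\[
\Sigma:=\bigl(Q^{-1}\Z\cap[-G,G]\bigr)^{dr},
\]
whose size does not depend on $m$. Moreover,
\[
\bigl|a_j(x)\cdot a'_j(y)-z[j]\bigr|\le dr\cdot2G/Q=1/4 .
\]
Fix $\zeta\in V$. If $z\ne\zeta$, then (ii) gives a coordinate $j$ with $|z[j]-\zeta[j]|\ge1$. Hence
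\begin{equation}\label{eq:local}
z=\zeta\quad\Longleftrightarrow\quad\bigl|a_j(x)\cdot a'_j(y)-\zeta[j]\bigr|\le1/2\ \text{ for all }j\in[N].
\end{equation}
Define Boolean vectors indexed by $(j,\sigma)\in[N]\times\Sigma$ as follows:
\[
f_\zeta(x)_{j,\sigma}=1\iff a_j(x)=\sigma,\qquad\quad
g_\zeta(y)_{j,\sigma}=1\iff\bigl|\sigma\cdot a'_j(y)-\zeta[j]\bigr|>1/2 .
\]
Their inner product counts the coordinates $j$ at which the test in \eqref{eq:local} fails. It is therefore zero exactly when $z=\zeta$. By \eqref{eq:V}, the maps $(f_\zeta,g_\zeta)_{\zeta\in V}$ form a cover of $\Zero_{d,m}$. Its size is at most $2^{\eps m}$, and its width is $N|\Sigma|\le6|\Sigma|m$. \qed

\section{The Equivalence via Uniform Reductions}\label{sec:uniform}

In this section, hidden constants may depend on the parameters that are declared fixed, and such constants are built into the algorithms.

\subsection{From Orthogonal Vectors to Geometry}

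The first lemma follows the uniformization in \cite{Che20,SXY26}.

\begin{lemma}[Uniform Encoders]\label{lem:uniform-pack}
There is an absolute integer $\kappa\ge1$ with the following property. For every fixed $L\ge2$, given $b$, we can construct a $(b,L)$-encoder of height $L^{\kappa b}$ in $2^{o(b)}$ time. Afterwards $\alpha$, and $\psi$ on $O(b)$-bit arguments, can be evaluated in $\poly(b)$ time.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pack}, encoders for finitely many values of $b$ can be stored in the algorithm, so let $b$ be large. Put $b_1:=\ceil{\log b}$.

Suppose we have a $(b_1,L)$-encoder $\alpha_1$ of height $H=L^{\kappa_1b_1}$, with $\kappa_1\ge1$. Put $q:=\ceil{b/b_1}$ and $X:=2LH^2\ge q$. By Fact~\ref{fact:primes}, we can find distinct primes $p_1,\dots,p_q\in(X,X^2]$ in $\poly(b)$ time. Pad a block $a$ and cut it into chunks $a^{(1)},\dots,a^{(q)}$ of length $b_1$. Let $\alpha(a)$ be the least nonnegative integer that is congruent to $\alpha_1(a^{(h)})$ modulo $p_h$ for every $h$. Then
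\[
\sum_i\alpha(x_i)\alpha(y_i)\equiv\sum_i\alpha_1(x_i^{(h)})\,\alpha_1(y_i^{(h)})\pmod{p_h}.
\]
The right side lies in $[-X/2,X/2]$, so its residue determines it. Decoding these $q$ numbers and adding the results gives $x\cdot y$. The new height is at most $X^{2q}\le L^{8\kappa_1b_1q}\le L^{16\kappa_1b}$.

Apply this step twice, starting from block length $b_2:=\ceil{\log b_1}$. At that length there are only $2^{\polylog b}$ maps of height $L^{\kappa_0b_2}$. We can test each of them, and tabulate its decoder, by listing all $4^{Lb_2}=\polylog b$ input pairs. Some map passes by Lemma~\ref{lem:pack}. Thus $\kappa=256\kappa_0$ works.
\end{proof}

Trying each value of the encoded inner product already reduces OV in dimension $m$ to $2^{O(m\log d/d)}$ instances of $\Z$-OV in fixed dimension $d=L+1$, with an absolute constant in the exponent. The corresponding count in \cite{SXY26} is $2^{O(m\log d/\sqrt d)}$. To get optimal coordinates for all four problems, we use several encoders in parallel.

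\begin{proposition}[Reduction to a Small Grid]\label{prop:forward}
Fix $c\ge1$, $\eps\in(0,1)$, and one of the four problems $\Pi$. There is an integer $C$ such that, for $C\le d\le2\log n$, OV on $n$ vectors in dimension $\ceil{c\log n}$ reduces in $O(n^{1+\eps})$ time to at most $n^\eps$ instances of $\Pi$ in dimension $d$ with coordinates at most $n^{C/d}$. Each instance has two lists of $n$ points, or one list of $2n$ points for Furthest Pair.
\end{proposition}

\begin{proof}
Put $m:=\ceil{c\log n}\le2c\log n$. Fix $L\ge2$ with $24\kappa c\log L/L\le\eps/10$, and set
\[
C:=20(L+1)^2,\qquad k:=\Bigl\lfloor\frac{d}{10(L+1)^2}\Bigr\rfloor,\qquad b:=\Bigl\lceil\frac m{kL}\Bigr\rceil .
\]
Then $k\ge d/C$. Also $kL\le m$, so $kb\le2m/L$. Take the encoder of Lemma~\ref{lem:uniform-pack}, of height $H:=L^{\kappa b}$, and put $U:=(LH^2)^2\le L^{6\kappa b}$. By the choice of $L$,
\begin{equation}\label{eq:U}
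U^k\le L^{12\kappa m/L}\le n^{\eps/10}.
\end{equation}

Pad each Boolean vector and cut it into $k$ groups, each with $L$ blocks of $b$ bits. Write $x_{h,i}$ for block $i$ of group $h$. Let
\[
s_h(x,y):=\sum_{i=1}^L\alpha(x_{h,i})\alpha(y_{h,i}),\qquad V:=\{v\in\Z:|v|\le LH^2,\ \psi(v)=0\}.
\]
Then $x\cdot y=0$ if and only if $(s_1,\dots,s_k)\in V^k$. We create one instance for each $(v_1,\dots,v_k)\in V^k$. Since $|V|\le U$, there are at most $n^{\eps/10}$ instances. Put
\[
\hat x_h:=(\alpha(x_{h,1}),\dots,\alpha(x_{h,L}),1),\qquad
\hat y_h:=(\alpha(y_{h,1}),\dots,\alpha(y_{h,L}),-v_h).
\]
Map $x$ to the concatenation of the tensors $\hat x_h\otimes\hat x_h$, and map $y$ to the concatenation of the tensors $-\hat y_h\otimes\hat y_h$. These vectors have dimension $k(L+1)^2\le d/10$ and entries at most $U$. Their inner product is
\[
-\sum_{h=1}^k\bigl(s_h(x,y)-v_h\bigr)^2 .
\]
This number is never positive, and it is zero exactly when $s_h=v_h$ for all $h$. So the OV instance has an orthogonal pair if and only if some new instance has a pair with inner product $0$. Such a pair, if present, has maximum inner product. This handles $\Z$-OV and $\Z$-Max-IP.

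For the two distance problems apply Lemma~\ref{lem:distance}, which multiplies the dimension by $10$ and gives coordinates at most $2U$. In all cases, pad with zeros to dimension $d$. By \eqref{eq:U}, we have $2U\le U^2\le n^{1/k}\le n^{C/d}$. The encoder, the set $V$ and the table in Lemma~\ref{lem:distance} take $U^5\polylog n=O(n)$ time to build. Each instance takes a further $n\polylog n$ time.
\end{proof}

\subsection{From Geometry to Orthogonal Vectors}

\begin{definition}[Coverable Family]
A family of predicates $(P_m)_{m\ge1}$ is \emph{coverable} if, for every fixed $\eps>0$, each $P_m$ has a cover of size at most $2^{\eps m}$ and width $O(m)$ that can be constructed in $2^{o(m)}$ time. Here ``constructed'' means that afterwards $f_t(x)$ and $g_t(y)$ can be computed from $(t,x)$ and $(t,y)$ in $\poly(m)$ time.
\end{definition}

It suffices to check this for large $m$, since trivial covers handle finitely many $m$. We first replace a congruence by a small number of equations.

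\begin{lemma}[Few Quotients]\label{lem:quotient}
Let $p\ge2$ and $r\ge1$ be integers, and put $B:=\ceil{p^{1/r}}$. There are polynomial-time maps $x\mapsto x'$ and $y\mapsto y'$ from $\Z^d$ to $\{0,\dots,p-1\}^{dr}$ such that
\[
p\mid x\cdot y\quad\Longleftrightarrow\quad(x',1)\cdot(y',-ep)=0\ \text{ for some integer }0\le e<drB .
\]
\end{lemma}

\begin{proof}
Let $x'_{i,0},\dots,x'_{i,r-1}$ be the base-$B$ digits of $x_i\bmod p$, and let $y'_{i,h}:=B^hy_i\bmod p$. Then $x'\cdot y'\equiv x\cdot y\pmod p$ and $0\le x'\cdot y'<drBp$.
\end{proof}

\begin{lemma}[Uniform Equality Test]\label{lem:zero}
For every fixed $d$, the family $(\Zero_{d,m})_m$ is coverable.
\end{lemma}

\begin{proof}
Fix a rational $\eps\in(0,1)$ and put $r:=\ceil{7/\eps}$. For large $m$, set
\[
d':=dr+1,\qquad m':=\ceil{4\log m},\qquad q:=\ceil{3m/\log m},
\]
so that $qm'\le13m$. Use Fact~\ref{fact:primes} to find $q$ distinct primes in $(m,m^2]$. Their product exceeds $8^m>d\,4^m\ge|x\cdot y|$. Hence $x\cdot y=0$ if and only if each of these primes divides $x\cdot y$.

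Apply Lemma~\ref{lem:quotient} to each prime. The number of ways to choose all $q$ quotients $e$ is at most
\[
(2dr\,m^{2/r})^q=2^{6m/r+o(m)}\le2^{\eps m}.
\]
The resulting equations have dimension $d'$ and entries at most $m^4\le2^{m'}$. Thus $\Zero_{d,m}$ is a disjunction of at most $2^{\eps m}$ conjunctions of $q$ tests $\Zero_{d',m'}$. In each test, the two arguments are computed separately from $x$ and from $y$. By Fact~\ref{fact:closure}, a cover of $\Zero_{d',m'}$ of size at most $2^{\gamma m'}$ and width at most $Cm'$ gives a cover of $\Zero_{d,m}$ with
\begin{equation}\label{eq:compose}
\text{size at most }2^{(\eps+13\gamma)m}\qquad\text{and}\qquad\text{width at most }13Cm .
\end{equation}
Evaluating one of the new maps takes $\poly(m)$ time and $q$ evaluations of the old maps.

Repeat this step once, with $d'':=d'r+1$ and $m'':=\ceil{4\log m'}=O(\log\log m)$. By Lemma~\ref{lem:unpack}, $\Zero_{d'',m''}$ has a cover of size at most $2^{\eps m''}$ and width at most $Cm''$, where $C$ depends only on $d$ and $\eps$. The full table of such a cover has $2^{O(m'')}=\polylog m$ bits, and a table can be checked in $\polylog m$ time. Exhaustive search finds one in $2^{\polylog m}=2^{o(m)}$ time.

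Two applications of \eqref{eq:compose} now give a cover of $\Zero_{d,m}$ of size at most $2^{183\eps m}$ and width at most $169Cm$. Since $\eps$ was arbitrary, the family is coverable.
\end{proof}

For sums, an inequality can be reduced to equations by guessing a scale and discarding low-order bits \cite{VW13}. Splitting one factor into digits lets us do the same for inner products.

\begin{lemma}[Uniform Sign Test]\label{lem:pos}
For every fixed $d$, the family $(\Pos_{d,m})_m$ is coverable.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$, and put $r:=\ceil{2/\eps}$, $B:=2^{\ceil{(m+1)/r}}$ and $E:=drB$. Write $x_i=\sum_{h=0}^{r-1}x_{i,h}B^h$ with integers $|x_{i,h}|<B$. Let $J$ be the set of integers $j$ with $4^{-m}\le2^j\le4E$. For $j\in J$ define
\[
S_j:=\sum_{i,h}x_{i,h}\,\floor{2^jB^hy_i},\qquad\text{so that}\qquad|S_j-2^j\,x\cdot y|\le E .
\]
We claim that $x\cdot y>0$ if and only if $E<S_j\le5E$ for some $j\in J$. If $S_j>E$, then $x\cdot y>0$. Conversely, suppose $1\le x\cdot y\le d\,4^m$. Choose the integer $j$ with $2E<2^j\,x\cdot y\le4E$. Then $j\in J$ and $E<S_j\le5E$.

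For large $m$, there are $4E|J|=O(m2^{m/r})\le2^{\eps m}$ choices of $j\in J$ and an integer $v\in(E,5E]$. For each choice, the equation $S_j=v$ says that the vectors
\[
\bigl((x_{i,h})_{i,h},\,1\bigr)\qquad\text{and}\qquad\bigl((\floor{2^jB^hy_i})_{i,h},\,-v\bigr)
\]
are orthogonal. Their entries are at most $2^{3m+O(1)}\le2^{4m}$. Apply Lemma~\ref{lem:zero} to $\Zero_{dr+1,4m}$ and take the disjunction over $(j,v)$. The resulting cover has size at most $2^{5\eps m}$ and width $O(m)$.
\end{proof}

A \emph{semialgebraic predicate} $\Phi(x,y)$ is a Boolean combination of finitely many conditions $F(x,y)=0$ and $F(x,y)>0$, where each $F$ is a polynomial with integer coefficients. Let $\Phi_m$ be its restriction to integer vectors with entries at most $2^m$.

\begin{theorem}[Semialgebraic Predicates]\label{thm:semi}
For every fixed semialgebraic predicate $\Phi$, the family $(\Phi_m)_m$ is coverable.
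\end{theorem}

\begin{proof}
Exactly one of $F=0$, $F>0$ and $-F>0$ holds, so we may assume that $\Phi$ has no negations. Group the terms of each $F$ by their monomial in $x$. This writes $F(x,y)=\hat x\cdot\hat y$, where $\hat x$ depends only on $x$ and $\hat y$ only on $y$. Both vectors have constant dimension and $O(m)$-bit entries. Apply Lemma~\ref{lem:zero} or Lemma~\ref{lem:pos} to each condition with a parameter $\eps'$, and combine the covers by Fact~\ref{fact:closure}. The result has width $O(m)$ and size at most $K2^{K\eps'm}$, where $K$ depends only on $\Phi$. For $\eps'=\eps/(2K)$ and large $m$, the size is at most $2^{\eps m}$.
\end{proof}

Theorem~\ref{thm:semi} is enough for constant dimension. By also guessing partial sums, as in the Boolean case \cite{CW19}, we can handle any dimension in which a point has $O(\log n)$ bits in total.

\begin{proposition}[Reduction to OV]\label{prop:backward}
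Fix $c\ge1$, $\eps\in(0,1)$, and one of the four problems $\Pi$. Consider instances in dimension $d$ with coordinates at most $2^b$, where $b\ge1$ is an integer and $db\le c\log n$. They can be solved in $O(n^{1+\eps})$ time with $O(n^\eps)$ calls to OV on $n$ vectors in dimension $O(\log n)$.
\end{proposition}

\begin{proof}
Define a score $\varphi(x,y)$ as $x\cdot y$ for $\Z$-OV and $\Z$-Max-IP, as $-\|x-y\|_2^2$ for Bichromatic Closest Pair, and as $\|x-y\|_2^2$ for Furthest Pair. In the last case let both lists equal the input list. We first show how to decide, for an integer $T$, whether some pair has $\varphi\ge T$.

Fix $L$ with $c(2+\log(12L))/L\le\eps/4$. Pad the points with zeros and split their coordinates into $k:=\ceil{d/L}$ groups of size $L$. Then $\varphi=\varphi_1+\dots+\varphi_k$, where $\varphi_h$ is the score of group $h$ and $|\varphi_h|\le W:=L4^{b+1}$. We try all integers $s_1,\dots,s_{k-1}\in[-W,W]$. The number of choices is
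\[
(2W+1)^{k-1}\le(12L\cdot4^b)^{d/L}\le2^{db(2+\log(12L))/L}\le n^{\eps/4}.
\]
Let $s_k$ be $T-s_1-\dots-s_{k-1}$, clipped to the interval $[-W-1,W+1]$. A pair has $\varphi\ge T$ if and only if, for some choice,
\[
\varphi_h=s_h\ \text{ for all }h<k\qquad\text{and}\qquad\varphi_k\ge s_k .
\]
Regard $s_h$ as an extra coordinate of group $h$ of $y$. Each of these $k$ conditions is then one of two fixed semialgebraic predicates, on entries at most $2^m$ with $m:=\ceil{\log(W+1)}$. We have $km\le c'\log n$ for a constant $c'$ depending only on $c$ and $L$.

Apply Theorem~\ref{thm:semi} with parameter $\eps/(4c')$. By Fact~\ref{fact:closure}, the predicate $\varphi\ge T$ has a cover of size at most $n^{\eps/4}\cdot n^{\eps/4}$ and width $O(km)=O(\log n)$. It takes $n^{o(1)}$ time to construct. Applying each pair of maps to the two lists gives one OV instance, in $n\polylog n$ time. Some pair has $\varphi\ge T$ exactly when one of these instances has an orthogonal pair. Using $\varphi_k=s_k$ as the last condition decides instead whether some pair has $\varphi=T$.

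For $\Z$-OV we use the equality test with $T=0$. For the other problems, binary search finds the optimal score with $O(\log n)$ decisions. A further $O(\log n)$ decisions locate a pair, by repeatedly halving the lists and padding them with repetitions.
\end{proof}

\subsection{The Complexity of the Low-Dimensional Problems}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\Pi$ be Furthest Pair, Bichromatic Closest Pair, $\Z$-Max-IP or $\Z$-OV, and let $\eps\in(0,1)$.
\begin{enumerate}
\item There is an integer $C$ with the following property. Let $d(n)$ be constructible, with $C\le d(n)\le\log n$ for all large $n$. If $\Pi$ in dimension $d(n)$ with coordinates at most $n^{C/d(n)}$ has an $O(n^a)$-time algorithm, where $a\ge1$, then $a>\tau-\eps$.
\item For every fixed $c$, the instances of $\Pi$ in dimension $d$ with coordinates at most $2^b$, where $b\ge1$ is an integer and $db\le c\log n$, can be solved in $O(n^{\tau+\eps})$ time.
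\end{enumerate}
Consequently, for every fixed $c>0$, the exponent of $\Pi$ in constant dimension $d$ with coordinates at most $n^c$ is at most $\tau$, and it tends to $\tau$ as $d\to\infty$.
\end{theorem}

\begin{proof}
For part 1, choose $c\ge1$ with $\tau_c>\tau-\eps/2$. Let $C$ be given by Proposition~\ref{prop:forward} for $c$ and $\eps/2$. Run that reduction with $d=d(n)$, or with $d=d(2n)$ for Furthest Pair, and solve every instance with the assumed algorithm. This solves OV in dimension $\ceil{c\log n}$ in $O(n^{a+\eps/2}\log n)$ time. Hence $a\ge\tau_c-\eps/2>\tau-\eps$.

For part 2, apply Proposition~\ref{prop:backward} with $\eps/3$. By the definition of $\tau$, each OV call can be answered in $O(n^{\tau+\eps/3})$ time.

For the last statement, part 2 applies to every constant $d$, and part 1 applies to every constant $d\ge\max\{C,C/c\}$.
\end{proof}

\begin{corollary}[OVH Is Necessary and Sufficient]\label{cor:iff}
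For each of the four problems $\Pi$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item OVH holds.
\item For every $\delta>0$ there is a constant $k$ such that $\Pi$ in dimension at most $k$, with coordinates at most $n^k$, has no $O(n^{2-\delta})$-time algorithm.
\item For every function $D(n)=\omega(1)$ and every $\delta>0$, the problem $\Pi$ in dimension at most $D(n)$, with coordinates at most $n$, has no $O(n^{2-\delta})$-time algorithm.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\tau=2$, then part 1 of Theorem~\ref{thm:main} with the constant dimension $d=C$ gives (b) and (c).

Suppose $\tau<2$, and fix a rational $\delta>0$ with $\tau<2-3\delta$. By part 2, for each $k$ some program $M_k$ solves the instances in (b) in $O(n^{2-3\delta})$ time. So (b) fails.

To refute (c), we merge the programs $M_k$ by Levin's universal search \cite{Lev73}. Fix an enumeration of all programs, and run each of the first $\ceil{\log n}$ of them for $\ceil{n^{2-2\delta}}$ steps. Output the best input pair that any of them reports. For $\Z$-OV, output a reported pair that is indeed orthogonal, and output ``none'' if there is no such pair.

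Choose increasing thresholds $n_k\ge2^k$ such that, for $n\ge n_k$, the program $M_k$ is among those simulated and halts in time on its instances. Put $D(n):=\max\{k:n_k\le n\}$, and use $D(n)=1$ and brute force for $n<n_1$. Then $D(n)=\omega(1)$. The merged algorithm is correct in dimension at most $D(n)$, even for coordinates up to $n^{D(n)}$, and it takes $O(n^{2-\delta})$ time.
\end{proof}

Statement (c) ranges over all functions $D=\omega(1)$, whereas \cite{SXY26} states its lower bound for constructible $D$. We do not claim that the function $D$ built in the last proof is constructible.

\begin{corollary}[Grid Size and Approximation]\label{cor:approx}
Assume OVH. Let $\delta\in(0,1)$ and $0\le h(d)=o(d)$. For every sufficiently large constant dimension $d$:
\begin{enumerate}
\item none of the four problems can be solved in $O(n^{2-\delta}U^{h(d)})$ time on coordinates at most $U$;
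\item no algorithm, given $\eta\in(0,1)$, finds a $(1+\eta)$-approximate furthest pair or bichromatic closest pair in $O(n^{2-\delta}\eta^{-h(d)})$ time.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $C$ from Theorem~\ref{thm:main} with $\eps=\delta/2$. Put $U:=\floor{n^{C/d}}$ and $\eta:=1/(16dU^2)$. Squared distances are integers in $[0,4dU^2]$, so distinct ones differ by a factor of at least $1+4\eta>(1+\eta)^2$. A $(1+\eta)$-approximate pair is therefore optimal. Both $U^{h(d)}$ and $\eta^{-h(d)}$ are $O(n^{2Ch(d)/d})$, which is $O(n^{\delta/2})$ for large $d$. Either algorithm would contradict part 1 of Theorem~\ref{thm:main}.
\end{proof}

We end with further problems that reduce to OV. The second item uses the reduction from degeneracy testing to a pair problem given by Chan and Zheng \cite{CZ24}.

\begin{corollary}\label{cor:more}
Fix $\eps>0$ and a dimension $d$.
\begin{enumerate}
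\item For a fixed semialgebraic predicate $\Phi$ and two lists of $n$ integer points with $O(\log n)$-bit coordinates, we can decide whether some pair satisfies $\Phi$ in $O(n^{\tau+\eps})$ time.
\item Given $n$ points in $\Z^d$ with $O(\log n)$-bit coordinates, we can decide whether $d+1$ of them lie on a hyperplane in $O(n^{\tau\ceil{(d+1)/2}+\eps})$ time.
\item $\Z$-OV in dimension $d$ with $n^{o(1)}$-bit entries has a randomized $O(n^{\tau+\eps})$-time algorithm.
\end{enumerate}
\end{corollary}

\begin{proof}
For item 1, Theorem~\ref{thm:semi} with $m=O(\log n)$ gives at most $n^{\eps/2}$ instances of OV in dimension $O(\log n)$.

For item 2, put $k:=\ceil{(d+1)/2}$. List all $k$-tuples of input points on one side and all $(d+1-k)$-tuples on the other, together with their indices. Each list has at most $n^k$ elements. The condition that the $d+1$ indices are distinct and the affine determinant of the points vanishes is semialgebraic. Now apply item 1.

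For item 3, choose a random prime $p\in[n^4,2n^4]$. The nonzero inner products have $n^{2+o(1)}$ prime factors in total, so with probability $1-o(1)$ none of them is divisible by $p$. Lemma~\ref{lem:quotient} with $r=\ceil{8/\eps}$ gives $O(n^{\eps/2})$ instances of $\Z$-OV in dimension $dr+1$ with $O(\log n)$-bit entries. Apply part 2 of Theorem~\ref{thm:main} to each, with parameter $\eps/4$.
\end{proof}

\begin{thebibliography}{AESW90}

\bibitem[AESW90]{AESW90}
P.~K. Agarwal, H.~Edelsbrunner, O.~Schwarzkopf, and E.~Welzl.
Euclidean minimum spanning trees and bichromatic closest pairs. In \emph{SoCG}, 1990.

\bibitem[ALW14]{ALW14}
A.~Abboud, K.~Lewi, and R.~Williams.
Losing weight by gaining edges. In \emph{ESA}, 2014.

\bibitem[BV11]{BV11}
Z.~Brakerski and V.~Vaikuntanathan.
Efficient fully homomorphic encryption from (standard) LWE. In \emph{FOCS}, 2011.

\bibitem[Cha93]{Cha93}
B.~Chazelle.
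Cutting hyperplanes for divide-and-conquer. \emph{Discrete Comput. Geom.}, 9:145--158, 1993.

\bibitem[Che20]{Che20}
L.~Chen.
On the hardness of approximate and exact (bichromatic) maximum inner product. \emph{Theory Comput.}, 16:1--50, 2020.

\bibitem[Chu26]{Chu26}
N.~Chukhin.
Exhaustive search is hard to beat in constant depth for hyperclique and orthogonal vectors. arXiv:2611.06231, 2026.

\bibitem[CW19]{CW19}
L.~Chen and R.~Williams.
An equivalence class for orthogonal vectors. In \emph{SODA}, 2019. Full version: arXiv:1811.12017.

\bibitem[CZ24]{CZ24}
T.~M. Chan and D.~W. Zheng.
Hopcroft's problem, log* shaving, two-dimensional fractional cascading, and decision trees. \emph{ACM Trans. Algorithms}, 20(3), 2024. arXiv:2111.03744.

\bibitem[EOS86]{EOS86}
H.~Edelsbrunner, J.~O'Rourke, and R.~Seidel.
Constructing arrangements of lines and hyperplanes with applications. \emph{SIAM J. Comput.}, 15(2):341--363, 1986.

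\bibitem[Fis26]{Fis26}
N.~Fischer.
The hyperclique hypothesis is false. arXiv:2611.03880, 2026.

\bibitem[Fro76]{Fro76}
K.~K. Frolov.
Upper error bounds for quadrature formulas on function classes. \emph{Dokl. Akad. Nauk SSSR}, 231:818--821, 1976.

\bibitem[GS64]{GS64}
E.~S. Golod and I.~R. Shafarevich.
On the class field tower. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 28(2):261--272, 1964.

\bibitem[Gur03]{Gur03}
V.~Guruswami.
Constructions of codes from number fields. \emph{IEEE Trans. Inform. Theory}, 49(3):594--603, 2003.

\bibitem[Len86]{Len86}
H.~W. Lenstra, Jr.
Codes from algebraic number fields. In \emph{Mathematics and Computer Science II}, North-Holland, 1986.

\bibitem[Lev73]{Lev73}
L.~A. Levin.
Universal sequential search problems. \emph{Probl. Inf. Transm.}, 9(3):265--266, 1973.

\bibitem[Mat92]{Mat92}
J.~Matou\v{s}ek.
Efficient partition trees. \emph{Discrete Comput. Geom.}, 8:315--334, 1992.

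\bibitem[Neu99]{Neu99}
J.~Neukirch.
\emph{Algebraic Number Theory}. Springer, 1999.

\bibitem[Ope26]{Ope26}
OpenAI.
Planar point sets with many unit distances. Preprint, 2026.

\bibitem[Roq67]{Roq67}
P.~Roquette.
On class field towers. In J.~W.~S. Cassels and A.~Fr\"ohlich, editors, \emph{Algebraic Number Theory}, Chapter IX. Academic Press, 1967.

\bibitem[SXY26]{SXY26}
B.~Saha, Y.~Xu, and C.~Ye.
Furthest pair requires quadratic time in superconstant dimension under SETH. arXiv:2606.25887, 2026.

\bibitem[VW13]{VW13}
V.~Vassilevska Williams and R.~Williams.
Finding, minimizing, and counting weighted subgraphs. \emph{SIAM J. Comput.}, 42(3):831--854, 2013.

\bibitem[Wil05]{Wil05}
R.~Williams.
A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theor. Comput. Sci.}, 348(2--3):357--365, 2005.

\bibitem[Wil18]{Wil18}
R.~Williams.
On the difference between closest, furthest, and orthogonal pairs: Nearly-linear vs barely-subquadratic complexity. In \emph{SODA}, 2018.

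\bibitem[Yao82]{Yao82}
A.~C. Yao.
On constructing minimum spanning trees in $k$-dimensional spaces and related problems. \emph{SIAM J. Comput.}, 11(4):721--736, 1982.

\end{thebibliography}

\appendix

\section{Tools from Number Theory}\label{app:nt}

We derive Proposition~\ref{prop:lattice} from one classical theorem. For a number field $K$, let $\OO_K$ be its ring of integers and $\Delta_K$ its discriminant.

\begin{theorem}[Golod--Shafarevich \cite{GS64}; see \cite{Roq67}]\label{thm:gs}
Some real quadratic field $F$ has an infinite $2$-class field tower. In particular, $F$ has Galois extensions of arbitrarily large $2$-power degree that are unramified at all finite and infinite places.
\end{theorem}

One may take $F=\Q(\sqrt{2\cdot3\cdot5\cdot7\cdot11\cdot13\cdot17\cdot19})$.

\subsection{Lattice Points in Boxes}

Call a full-rank lattice $\Gamma\subseteq\R^N$ \emph{$\mu$-admissible}, for $\mu>0$, if $\prod_j|z[j]|\ge\mu^N$ for all nonzero $z\in\Gamma$. Its dual is $\Gamma^*:=\{\xi:\xi\cdot z\in\Z\text{ for all }z\in\Gamma\}$. The next two arguments are standard in the analysis of Frolov's cubature formulas \cite{Fro76}. We give them in full because the dependence on $N$ matters here.

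\begin{lemma}[Packing]\label{lem:packing}
A box of volume at most $W^N$ contains at most $(1+W/\mu)^N$ points of a $\mu$-admissible lattice.
\end{lemma}

\begin{proof}
Cut every side into $\floor{W/\mu}+1$ equal parts. Each resulting box has volume less than $\mu^N$. If two lattice points lie in the same small box, their difference $z$ has $\prod_j|z[j]|<\mu^N$, so they coincide.
\end{proof}

\begin{lemma}[Covering]\label{lem:covering}
If $\Gamma^*$ is $7$-admissible, then every translate of $[-1,1]^N$ contains a point of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\phi(z):=\prod_j\max\{0,1-|z[j]|\}$. This function is continuous and vanishes outside $[-1,1]^N$. Its Fourier transform is
\[
\hat\phi(\xi)=\prod_j\Bigl(\frac{\sin\pi\xi[j]}{\pi\xi[j]}\Bigr)^2\ge0,\qquad\hat\phi(0)=1 .
\]
For nonzero $\xi\in\Gamma^*$, let $k_j$ be the least nonnegative integer with $|\xi[j]|\le2^{k_j}$. Call $k=(k_1,\dots,k_N)$ the type of $\xi$, and put $|k|:=\sum_jk_j$. If $k_j\ge1$, then $\pi|\xi[j]|>2^{k_j}$. Hence $\hat\phi(\xi)\le4^{-|k|}$.

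If type $k$ occurs, then admissibility gives $2^{|k|/N}\ge7$. The points of this type lie in a box of volume $(2\cdot2^{|k|/N})^N$. By Lemma~\ref{lem:packing}, their number is at most
\[
\Bigl(1+\tfrac27\,2^{|k|/N}\Bigr)^N\le(3/7)^N\,2^{|k|}.
\]
Summing over all types gives
\[
\sum_{\xi\in\Gamma^*\setminus\{0\}}\hat\phi(\xi)\le(3/7)^N\sum_{k\in\Z_{\ge0}^N}2^{-|k|}=(6/7)^N<1 .
\]
The periodization of $\phi$ over $\Gamma$ is continuous, and we have just shown that its Fourier series converges absolutely. So Poisson summation holds at every $t\in\R^N$:
\[
\sum_{z\in\Gamma}\phi(z-t)=\frac1{\det\Gamma}\sum_{\xi\in\Gamma^*}\hat\phi(\xi)\,e^{-2\pi i\,\xi\cdot t}\ge\frac{1-(6/7)^N}{\det\Gamma}>0 .
\]
Thus some $z\in\Gamma$ lies in $t+[-1,1]^N$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lattice}}

Let $F$ be as in Theorem~\ref{thm:gs}. Put $\rho:=|\Delta_F|^{1/2}$ and $R:=\ceil{14\rho}$. A finite $2$-group has a subgroup of every index dividing its order. By the Galois correspondence, for each power of two $N\ge2$ there is an everywhere unramified extension $K/F$ of degree $N/2$. Since no infinite place ramifies, $K$ is totally real. Since no finite place ramifies, the tower formula for discriminants gives $|\Delta_K|=|\Delta_F|^{N/2}=\rho^N$.

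Let $\sigma_1,\dots,\sigma_N$ be the real embeddings of $K$, and put
\[
\Lambda:=\{(\sigma_1(a),\dots,\sigma_N(a)):a\in\OO_K\}.
\]
This is a full-rank lattice. Property (i) holds because the $\sigma_j$ are ring homomorphisms. Property (ii) holds because $\prod_j\sigma_j(a)$ is the norm of $a$, which is a nonzero integer when $a\ne0$. Property (iii) is Lemma~\ref{lem:packing} with $\mu=1$.

For (iv), note that the dot product on $\R^N$ restricts to the trace form on $K$. So $\Lambda^*$ is the image of the inverse different
\[
\mathfrak D^{-1}=\{a\in K:\operatorname{Tr}_{K/\Q}(a\OO_K)\subseteq\Z\}.
\]
The different $\mathfrak D$ has norm $|\Delta_K|$ \cite[Chapter III, \S2]{Neu99}. For nonzero $a\in\mathfrak D^{-1}$, the ideal $a\mathfrak D$ is nonzero and integral, so $|\Delta_K|\prod_j|\sigma_j(a)|\ge1$. Thus $\Lambda^*$ is $(1/\rho)$-admissible.

Now take a box with side lengths $\ell_1,\dots,\ell_N$ and volume at least $R^N$. The map $T:=\operatorname{diag}(2/\ell_1,\dots,2/\ell_N)$ sends it to a translate of $[-1,1]^N$. The dual of $T\Lambda$ is $T^{-1}\Lambda^*$, and each of its nonzero points satisfies
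\[
\prod_j|\xi[j]|\ge\rho^{-N}\prod_j\frac{\ell_j}2\ge\Bigl(\frac R{2\rho}\Bigr)^N\ge7^N .
\]
Lemma~\ref{lem:covering}, applied to $T\Lambda$, shows that the box contains a point of $\Lambda$. \qed

\section{Reductions from \texorpdfstring{$\Z$}{Z}-Max-IP}

Inner products become distances once all vectors have the same length \cite{Wil18,Che20}. We equalize lengths one coordinate at a time, which keeps the entries integral and independent of the dimension.

\begin{lemma}\label{lem:distance}
$\Z$-Max-IP in dimension $r$ with entries at most an integer $U\ge1$ reduces to Furthest Pair, and to Bichromatic Closest Pair, in dimension $10r$ with coordinates at most $2U$. The reduction takes $O(nr)$ operations, after a table depending only on $U$ has been built with $O(U^5)$ operations.
\end{lemma}

\begin{proof}
By Lagrange's four-square theorem, for each integer $t$ with $|t|\le U$ there is $\nu(t)\in\Z^4$ with $t^2+\|\nu(t)\|_2^2=U^2$. Tabulate $\nu$ by exhaustive search. Replace each coordinate $x_i$ of a vector in $\calA$, and each coordinate $y_i$ of a vector in $\calB$, by ten coordinates:
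\[
x_i\mapsto(x_i,\ \nu(x_i),\ 0^4,\ 2U),\qquad y_i\mapsto(-y_i,\ 0^4,\ \nu(y_i),\ -2U).
\]
The images of $x\in\calA$ and $y\in\calB$ are at squared distance $18rU^2+2\,x\cdot y\ge16rU^2$. Two images from the same list are at squared distance at most $4rU^2$. Hence a furthest pair in the union has one point from each list, and it maximizes $x\cdot y$.

For Bichromatic Closest Pair, use $y_i$ in place of $-y_i$. The squared distance between the images becomes $18rU^2-2\,x\cdot y$, so a closest pair maximizes $x\cdot y$.
\end{proof}

\end{document}
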